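\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\setlist{itemsep=0pt,parsep=0pt}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Finf}{\mathbf{F}_{\infty}}
\newcommand{\FPinf}{\mathbf{FP}_{\infty}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}

\title{Embeddings into simple left-orderable groups of type $\Finf$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that a finitely generated group embeds in a simple left-orderable group of type $\Finf$ if and only if it is left-orderable and has solvable word problem. With no assumption on the word problem, every countable left-orderable group embeds in a simple left-orderable group of type $\FPinf$. In both cases, every left order of the given group extends to the simple group.
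\end{abstract}

\section{Introduction.}

A countable group is left-orderable exactly when it acts faithfully on the real line by orientation-preserving homeomorphisms, and for a long time no finitely generated \emph{simple} group of this kind was known. The first examples were found by Hyde and Lodha \cite{HL19}, and their construction was generalised by Matte Bon and Triestino \cite{MBT}. Later, Hyde and Lodha \cite{HL} proved that there are simple left-orderable groups which are finitely presented, and even of type $\Finf$. These groups consist of piecewise linear maps, which restricts their subgroups severely. In this article we determine all finitely generated subgroups of simple left-orderable groups of type $\Finf$.

\begin{thm}\label{thm:F}
A finitely generated group embeds in a simple left-orderable group of type $\Finf$ if and only if it is left-orderable and has solvable word problem.
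\end{thm}

The condition on the word problem is forced by finite presentability. It disappears for the homological version of the finiteness property.

\begin{thm}\label{thm:FP}
Every countable left-orderable group embeds in a simple left-orderable group of type $\FPinf$.
\end{thm}

Two lines of earlier work lead to these statements. Among left-orderable groups, Bludov and Glass \cite{BG} proved analogues of the embedding theorems of Higman \cite{Higman} and of Boone and Higman \cite{BH}. Darbinyan and Steenbock \cite{DS} embedded every countable left-orderable group in a finitely generated simple one. Neither paper provides finitely presented simple groups. Among arbitrary groups, recent preprints of OpenAI prove the Boone--Higman conjecture \cite{OAI1}, with a simple overgroup of type $\Finf$ \cite{OAI2}, and construct a group of type $\Finf$ containing all finitely presented groups \cite{OAI3}. Bartholdi and Mikhailov \cite{BM} embed every countable group in a group of type $\FPinf$. The simple groups of \cite{OAI2} are twisted Brin--Thompson groups, so they have torsion and are not left-orderable. Ours are amalgamated products, which we now describe.

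\begin{definition}
A subgroup $H_0\leq H$ is \emph{convex} if $H/H_0$ has an $H$-invariant total order. (This is called \emph{left relatively convex} in \cite{ADS}.) For an injective endomorphism $\phi$ of a group $K$, we write
$$K*_\phi=\langle K,t\mid t^{-1}kt=\phi(k)\text{ for }k\in K\rangle .$$
\end{definition}

We say that a countable group has solvable word problem if this holds for some generating sequence.

\begin{thm}\label{main}
Let $G$ be a countable left-orderable group. There are $3$-generated groups $K_1,K_2$, ascending HNN extensions $A_\nu=K_\nu*_{\phi_\nu}$, and an amalgam $S=A_1*_CA_2$ over a free group of rank $5$, such that:
\begin{enumerate}
\item $S$ is simple and left-orderable.
\item $G$ is a convex subgroup of $S$. In particular, every left order of $G$ extends to $S$.
\item $S$ is of type $\FPinf$. If $G$ has solvable word problem, then $S$ is of type $\Finf$.
\end{enumerate}
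\end{thm}

{\bf First observations.}
The groups of \cite{HL} have infinite geometric dimension and carry a nontrivial homogeneous quasimorphism. Our groups keep both features.

\begin{prop}
The group $S$ constructed in Section \ref{sec:proof} has infinite geometric dimension, and its space of homogeneous quasimorphisms is infinite dimensional. In particular, it has infinite commutator width.
\end{prop}

\begin{proof}
By Definition \ref{def:H} and Proposition \ref{fixed}, the nontrivial torsion-free group $K_1$ contains $K_1\times K_1$. So it contains $\ZZ^n$ for all $n$. By Proposition \ref{Cconvex}, $C$ is a proper convex subgroup of $A_1$ and $A_2$. Hence $|C\backslash A_1/C|\geq 3$ and $|A_2/C|\geq 2$, and under these conditions $H^2_b(S;\mathbf{R})$ is infinite dimensional \cite{Fujiwara}. As $H^2(S;\mathbf{R})$ is finite dimensional, the claim follows.
\end{proof}

{\bf Applications of the main theorem.}
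There are continuum many finitely generated left-orderable groups \cite{HL19}, and a countable group contains only countably many of them. So Theorem \ref{thm:FP} gives:

\begin{cor}
There are continuum many isomorphism types of simple left-orderable groups of type $\FPinf$.
\end{cor}

Theorem \ref{main} also applies to the direct sum of a sequence of left-orderable groups with uniformly solvable word problem. For instance, one simple group of homeomorphisms of $\mathbf{R}$ of type $\Finf$ contains $\mathbf{Q}$, all braid groups, and all finitely generated right-angled Artin groups. The first half of our construction yields a left-orderable form of the theorem of \cite{OAI3}.

\begin{thm}\label{universal}
There is a left-orderable group of type $\Finf$ whose finitely generated subgroups are, up to isomorphism, exactly the finitely generated recursively presented left-orderable groups.
\end{thm}

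\begin{remark}
Orderability of $G$ is used below only for the assertions about orders and convexity. Omitting these, the same proof embeds every countable group in a simple group of type $\FPinf$.
\end{remark}

{\bf The method and its sources.}
Our finiteness criterion (Proposition \ref{criterion}) is a form of those in \cite{OAI2,OAI3,BM}, which build on \cite{BDH,FFZ}. It asks for a finite system of commuting homomorphisms on which additivity forces a cancellation. The systems in those papers are realised in algebras over finite fields, or in complexes of groups, with no control on orders. We realise such a system using a graph product and one HNN extension, both of which preserve left-orderability. The underlying $4\times4$ grid is suggested by the magic squares of quantum information theory (see \cite{SZ}). Kleene's recursion theorem and an induction on length are also used to handle self-reference in \cite{OAI2}, for rings. Obtaining simplicity by prescribing an amalgamation goes back to Camm \cite{Camm}, whose edge groups are infinitely generated. Here the edge group is finitely generated and convex in both factors.

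\section{Preliminaries.}

We write $f^g=g^{-1}fg$ and $[f,g]=f^{-1}g^{-1}fg$. Groups act on cosets and on trees from the left. We write $F(a,b,\dots)$ for a free group with the given basis, and $|g|_H$ for word length in the chosen generators of $H$. Normal forms in amalgams and Britton's lemma are used as in \cite{LS}.

A \emph{cone} for $H_0\leq H$ is a subsemigroup $P$ with $H=P\sqcup H_0\sqcup P^{-1}$ and $H_0PH_0=P$. A cone exists exactly when $H_0$ is convex: put $gH_0<hH_0$ if $g^{-1}h\in P$. Convexity is transitive, and is preserved by taking preimages under homomorphisms. A normal subgroup is convex when the quotient is left-orderable. Every left order of a convex subgroup extends to the whole group. Left-orderability is preserved by extensions, and by limits in the space of marked groups (see \cite{GOD}).

\begin{prop}[{\cite[Theorem 17]{ADS}}]\label{ADS}
Suppose that each edge group of a graph of groups is convex in the adjacent vertex groups. Then each vertex group is convex in the fundamental group.
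\end{prop}

In particular, free products of left-orderable groups are left-orderable, and a free factor of a left-orderable group is convex.

The next statement is the main theorem of \cite{BORS}, applied to a recursive time bound. The overgroup then has a recursive isoperimetric function. See also \cite{OS}.

\begin{thm}\label{BORS}
Every finitely generated group with solvable word problem is an undistorted subgroup of a finitely presented group with solvable word problem.
\end{thm}

This overgroup need not be left-orderable. We get around this with an elementary variant of the Rips construction \cite{Rips}, based on Mikhailova's fibre product.

\begin{lem}\label{rips}
For every finitely presented group $\Pi$ there is a finitely presented left-orderable group $Q$ and an epimorphism $\pi:Q\to\Pi$ with finitely generated kernel. If $\Pi$ has solvable word problem, then so does $Q$.
\end{lem}

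\begin{proof}
Write $\Pi=F/R$ with $F$ free of finite rank. Let $E=F\times F$, and let $D\leq E$ consist of the pairs whose entries agree in $\Pi$. It is generated by the diagonal $\Delta$ and the pairs $(r,1)$, where $r$ is a defining relator. So the double $Q=E*_D\bar E$ is finitely presented. If $\Pi$ has solvable word problem, then membership in $D$ is decidable, and $Q$ has solvable word problem. The folding map $Q\to E$ is injective on the vertex groups. So its kernel is free, and $Q$ is left-orderable.

Define $\pi$ using the first coordinate on $E$ and the second coordinate on $\bar E$. Let $M\leq\ker\pi$ be generated by $1\times F\leq E$ and $F\times1\leq\bar E$. Since $\Delta$ normalises $M$ and together they generate $Q$, we have $Q=M\Delta$. An element of $\Delta\cap\ker\pi$ has the form $(1,r)(r,1)$ with $r\in R$, and lies in $M$ because $(r,1)\in D$. Hence $\ker\pi=M$.
\end{proof}

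Given groups $L,Q$, a subgroup $Q_0\leq Q$ and a homomorphism $\psi:Q_0\to L$, define
$$\cR(L,Q,\psi)=\langle L\times Q,\ d\mid q^d=q\,\psi(q)\text{ for }q\in Q_0\rangle .$$
This is the HNN extension that appears in Higman's rope trick \cite{Higman}. Let $\beta:\cR(L,Q,\psi)\to Q$ be the retraction that kills $L$ and $d$.

\begin{lem}\label{rope}
Let $H=\cR(L,Q,\psi)$, and suppose that $Q_1\leq Q$ meets every $Q$-conjugate of $Q_0$ trivially.
\begin{enumerate}
\item $\beta^{-1}(Q_1)$ is the free product of $L\times Q_1$ and a free group with basis $\{qdq^{-1}\}$, where $q$ ranges over any set of representatives for $Q_1\backslash Q/Q_0$.
\item If $L$ and $Q$ are left-orderable, then so is $H$, and $L$ and $\langle d\rangle$ are convex in $H$. If moreover $Q_1$ is convex in $Q$, then it is convex in $H$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\beta^{-1}(Q_1)$ act on the Bass--Serre tree of $H$, with base vertex $o$. The action is transitive on vertices, since $\beta(L\times Q)=Q$, and the stabiliser of $o$ is $L\times Q_1$. Edge stabilisers are trivial, since $\beta$ maps each $H$-conjugate of $Q_0$ injectively to a $Q$-conjugate of $Q_0$. The orbits of edges correspond to $Q_1\backslash Q/Q_0$, and the edge given by $q$ joins $o$ to $qdq^{-1}o$. This proves (1).

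For (2), first take $Q_1=1$. Then $\ker\beta$ is left-orderable and convex, and has $L$ and $\langle d\rangle$ as free factors. For the last claim, each subgroup in the chain $Q_1\leq L\times Q_1\leq\beta^{-1}(Q_1)\leq H$ is convex in the next.
\end{proof}

\begin{lem}\label{length}
Suppose that $L,Q$ are finitely generated, and that $\mu>0$ satisfies $|\psi(q)|_L\leq\mu|q|_Q$ for all $q\in Q_0$. Give weight $1$ to the generators of $L$, weight $\mu$ to those of $Q$, and weight $0$ to $d$. Let $w$ be a word of weight $\sigma$.
\begin{enumerate}
\item If $w$ represents $(h,q)\in L\times Q$ in $\cR(L,Q,\psi)$, then $|h|_L\leq\sigma$ and $\mu|q|_Q\leq\sigma$.
\item Suppose that a procedure decides, for a word $q$ in the generators of $Q$, whether $q=1$ and whether $q\in Q_0$, and in the latter case finds a word for $\psi(q)$ at most $\mu$ times as long as $q$. Then we can decide whether $w=1$ by applying this procedure to words no longer than $w$, and solving the word problem of $L$ for words of length at most $2\sigma$.
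\end{enumerate}
\end{lem}

\begin{proof}
Write each segment of $w$ between stable letters as a pair of words $(h,q)$. Define its size as the maximum of the length of $h$ and $\mu$ times the length of $q$. The total size is at most $\sigma$. A Britton reduction replaces $d^{-1}(h,q)d$ by $(\psi(q),q)$ when $q\in Q_0$ and $h=1$, or replaces $d(h,q)d^{-1}$ by $(1,q)$ when $q\in Q_0$ and $h=\psi(q)$. It then concatenates three segments. None of these moves increases the total size. Both claims now follow from Britton's lemma.
\end{proof}

\begin{lem}\label{countable}
Every left-orderable group $G=\langle g_1,g_2,\dots\rangle$ is a convex subgroup of a $3$-generated left-orderable group. If $G$ has solvable word problem, or a recursive presentation, on these generators, then the same holds for the overgroup.
\end{lem}

\begin{proof}
Take $\cR(G,F(a,b),\psi)$, where $\psi(b^{a^i})=g_i$ for $i\geq1$. It is generated by $a,b,d$, since $g_i=[b^{a^i},d]$. Apply Lemma \ref{rope} and Britton's lemma.
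\end{proof}

Our last tool is a graph product. Consider a $4\times4$ grid of \emph{cells}, and call its four rows and four columns \emph{lines}. For a finitely generated group $K$, take a copy $K_\omega=\{k_\omega\mid k\in K\}$ for each cell $\omega$. Let $\cG(K)$ be the quotient of their free product in which $K_\omega$ and $K_{\omega'}$ commute whenever $\omega\neq\omega'$ are collinear. We generate it by the copies of the generators of $K$. Each line $\ell$ gives a homomorphism
$$\delta_\ell:K\to\cG(K),\qquad \delta_\ell(k)=\prod_{\omega\in\ell}k_\omega .$$
Let $\cD(K)$ be the subgroup generated by the eight images.

A product of nontrivial syllables $k_\omega$ is \emph{reduced} if any two syllables with the same cell $\omega$ are separated by a syllable whose cell is not collinear with $\omega$. By Green's normal form theorem \cite{Green}, every product can be reduced by swapping adjacent syllables with distinct collinear cells, merging adjacent syllables with the same cell, and deleting trivial ones. The result is unique up to swaps. So a reduced product minimises both the number of syllables and the sum of their lengths.

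\begin{lem}\label{grid}
The following holds.
\begin{enumerate}
\item $\cD(K)$ is the free product of the eight groups $\delta_\ell(K)$. If $q=\delta_{\ell_1}(g_1)\cdots\delta_{\ell_n}(g_n)$ with $g_m\neq1$ and $\ell_m\neq\ell_{m+1}$ for all $m$, then $\sum_m|g_m|_K\leq|q|_{\cG(K)}$.
\item Each $K_\omega$ meets every conjugate of $\cD(K)$ trivially.
\item If $K$ is left-orderable, then so is $\cG(K)$, and each $K_\omega$ is convex in it.
\end{enumerate}
\end{lem}

\begin{proof}
{\bf Part $(1)$}. Expand $q$ into $n$ blocks of four syllables. Call a syllable of block $m$ \emph{private} if its cell lies on neither $\ell_{m-1}$ nor $\ell_{m+1}$. Distinct lines share at most one cell, so each block has at least two private syllables. For each cell $\omega$ and each maximal run of consecutive blocks whose lines contain $\omega$, move the $\omega$-syllables of the run into its first block, merge them, and delete the result if it is trivial. Private syllables are unaffected.

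Two remaining $\omega$-syllables are separated by a block $m$ with $\omega\notin\ell_m$. Exactly one cell of $\ell_m$ is collinear with $\omega$, so this block has a private syllable whose cell is not. Thus the product is reduced. It has at least $2n$ syllables, including two copies of each $g_m$. This proves (1).

{\bf Part $(2)$}. Suppose that $1\neq q\in\cD(K)$ is conjugate into $K_\omega$. The powers of $q$ have boundedly many syllables. By the preceding count, their normal forms in the free product $\cD(K)$ have boundedly many factors. So $q$ is conjugate to some $\delta_\ell(g)$. The image of $q$ in $K^{16}$ then has four nontrivial coordinates, a contradiction.

{\bf Part $(3)$}. For a set $\Sigma$ of cells, let $\cG_\Sigma$ be the corresponding graph product. We show by induction on $|\Sigma|$ that $\cG_{\Sigma'}$ is convex in $\cG_\Sigma$ for all $\Sigma'\subsetneq\Sigma$, including $\Sigma'=\emptyset$. Choose $\omega\in\Sigma\setminus\Sigma'$, and let $\Lambda$ consist of the other cells of $\Sigma$ collinear with $\omega$. Then $\cG_\Sigma=\cG_{\Sigma\setminus\{\omega\}}*_{\cG_\Lambda}(\cG_\Lambda\times K_\omega)$. The inductive hypothesis and Proposition \ref{ADS} complete the step.
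\end{proof}

\section{The proof.}\label{sec:proof}

By Lemma \ref{countable}, it suffices to prove Theorem \ref{main} for a finitely generated left-orderable group $G$, which we now fix. From here on, algorithms may use an oracle for the word problem of $G$, and \emph{computable} and \emph{enumerable} are understood accordingly. In the \emph{effective case}, when $G$ has solvable word problem, these words have their usual meaning.

\subsection{The groups $K_\nu$ and $A_\nu$.}

Let $\FF$ be the free group on a set $X$ of three letters. By a \emph{marked group} we mean a quotient of $\FF$. We shall define an operation $\Phi$ on marked groups, with $K\leq\Phi(K)$, and then find a fixed point. We begin with the relations that will force simplicity.

Take new letters $u,f,y,v,x$. Put $Y=F(y,v)$ and $y_e=y^{v^e}$ for $e\in\mathbf{N}$. A \emph{string} is a sequence $(w_1,\dots,w_n)$ in $\FF$ of even length $n\geq2$. Let $W_0,W_1,\dots$ be the standard numbering of the enumerable sets of strings. Computably list all pairs consisting of an index $e$ and a string $(w_1,\dots,w_n)\in W_e$. When a pair is listed, assign to it even integers $i_0<\dots<i_{n-1}$ that exceed all $|w_m|$ and all integers assigned earlier. Put
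\begin{equation}\label{tags}
p_m=u^{i_m}y_e^{i_m}u^{i_m}\quad(0\leq m<n),\qquad p_n=up_0,\qquad z_m=p_{m-1}w_mp_m^{-1}\quad(1\leq m\leq n).
\end{equation}
Let $\cZ_1$ consist of all words $z_m$ with $m$ odd, taken over all pairs, and let $\cZ_2$ consist of those with $m$ even. We perform the same construction for $\nu=1$ and $\nu=2$, and usually suppress $\nu$. Thus $\cZ=\cZ_\nu$.

Every word in $\cZ^{\pm1}$ has the form
\begin{equation}\label{form}
u^{i'}\cdot y_e^{\,i}\cdot(u^iwu^{-j})\cdot y_e^{-j}\cdot u^{-j'},
\end{equation}
where $i\neq j$ are even, $i,j>|w|$, $i'\in\{i,i+1\}$ and $j'\in\{j,j+1\}$. Since $n$ is even, each assigned integer is used by exactly one word of $\cZ$. So the word \eqref{form} is determined by any one of $i,i',j,j'$. As integers are assigned in increasing order, we can decide whether a given integer occurs, and compute the corresponding word.

For a marked group $K$, let
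$$B=\bigl(K*F(u,f)\bigr)*Y,$$
and let $Z\leq B$ be generated by $\cZ$. \emph{Syllables} in $B$ refer to this decomposition into two factors. The three middle terms of \eqref{form} are nontrivial syllables, and we call them the \emph{core} of the word.

\begin{lem}\label{cores}
For a nonempty reduced product of words in $\cZ^{\pm1}$, the core of every factor survives in the normal form in $B$. If the product is cyclically reduced, then every core survives in the cyclic normal form. In particular, no nontrivial element of $Z$ is conjugate into $K*F(u,f)$.
\end{lem}

\begin{proof}
The word \eqref{form} ends in $u^{-j'}$, and the only word of $\cZ^{\pm1}$ with leading exponent $j'$ is its inverse. So consecutive cores are separated by nontrivial powers of $u$.
\end{proof}

Define
$$V=V(K)=\langle B,x\mid [z,x]=1\text{ for }z\in\cZ\rangle,\qquad c=[x,u],$$
with generating set $X\cup\{u,f,y,v,x,c\}$. This is the group of Lemma \ref{rope} with $L=1$, $Q=B$ and $Q_0=Z$. So $V=\ker\beta\rtimes B$, and $\ker\beta$ is free on the elements $x_{bZ}=bxb^{-1}$, for $bZ\in B/Z$.

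Consider an algorithm that may ask questions about the word problem of $K$. We call it \emph{local} if, on inputs of length $r$, it asks only about words of length at most $\lambda r$, for some constant $\lambda$. Neither the algorithm nor the constant may depend on $K$.

\begin{lem}\label{V}
The following holds.
\begin{enumerate}
\item A local algorithm solves the word problem of $V$.
\item $|k|_V=|k|_K$ for $k\in K$, and $|c^n|_V=|n|$ for $n\in\ZZ$.
\item If $K$ is left-orderable, then so is $V$, and $K$ and $\langle c\rangle$ are convex in $V$.
\end{enumerate}
\end{lem}

\begin{proof}
{\bf Part $(1)$}. Expand the letters $c$. Britton reductions only delete letters $x^{\pm1}$, so it suffices to decide locally whether a word $b$ of length $r$ lies in $Z$. Compute its normal form. By Lemma \ref{cores}, its $Y$-syllables determine at most one reduced product $z$ of words in $\cZ^{\pm1}$ that can equal $b$. Since $|w|<i$ in \eqref{form}, $z$ has at most $r$ letters from $X^{\pm1}$. So testing $bz^{-1}=1$ requires questions of length at most $2r$.

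{\bf Parts $(2),(3)$}. There is a retraction $V\to K$ that kills the other generators, which gives the first equality. Since $u\notin Z$, the element $c=x_Z^{-1}x_{u^{-1}Z}$ belongs to a basis of $\ker\beta$, and $c^n$ has length $2|n|$ in the basis $\{x_{bZ}\}$. Each generator of $V$ contributes at most two such letters, so $|c^n|_V=|n|$. Now (3) follows from Lemma \ref{rope}. Indeed, $\langle c\rangle$ is a free factor of $\ker\beta$, and $K$ is a free factor of $B$ that meets the conjugates of $Z$ trivially.
\end{proof}

In the effective case, $\Gamma=V(\FF)\times G$ has solvable word problem by Lemma \ref{V}. Choose $\Pi\geq\Gamma$ by Theorem \ref{BORS}, and then $\pi:Q\to\Pi$ by Lemma \ref{rips}. These choices do not involve $K$.

\begin{definition}\label{def:H}
For a marked group $K$, define $V\leq H_1\leq H_2\leq H_3$ as follows.
\begin{enumerate}
\item $H_1=\cR(V,\cG(K),\psi_1)$, with stable letter $d$. Here $\psi_1:\cD(K)\to K\leq V$ sends $\delta_\ell(k)$ to $k$ if $\ell$ is the first row, and to $1$ for the other seven lines.
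\item $H_2$ is the HNN extension of $H_1$ with stable letters $s$ and $s_\omega$, one for each cell, and relations $c^s=d$ and $k^{s_\omega}=k_\omega$ for $k\in K\leq V$.
\item In the effective case, $H_3=\cR(H_2\times G,Q,\psi_3)$, with stable letter $d'$, where $\psi_3$ is the composite
$$\pi^{-1}(\Gamma)\to\Gamma\to V(K)\times G\leq H_2\times G.$$
Otherwise, $H_3=H_2\times G$.
\end{enumerate}
Each group is generated by its stable letters and the generators of its constituents.
\end{definition}

The first step will give the higher finiteness properties. The second puts $K$ in the normal closure of $c$, and makes all copies of $K$ conjugate. The third replaces the relations of $\Gamma$ by finitely many.

\begin{lem}\label{local}
There is an integer $\lambda\geq1$, independent of $K$, such that a local algorithm with constant $\lambda$ solves the word problem of $H_3$, and $|g|_V\leq\lambda|g|_{H_3}$ for all $g\in V$.
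\end{lem}

\begin{proof}
Green's reduction solves the word problem of $\cG(K)$ locally. By Lemma \ref{grid}(1), a word of length $r$ lies in $\cD(K)$ exactly when it equals a product of at most $r$ elements $\delta_\ell(\xi)$ with $\xi\in X^{\pm1}$. Trying all such products decides membership and computes $\psi_1$, locally. So Lemma \ref{length} applies with $\mu=1$. It gives a local algorithm for $H_1$, and shows that $V$ and $\cG(K)$ are isometrically embedded in $H_1$.

The subgroups $K$, $K_\omega$, $\langle c\rangle$ and $\langle d\rangle$ are isometrically embedded in $H_1$. This follows from Lemma \ref{V}(2), the retractions $\cG(K)\to K_\omega$, and the exponent sum of $d$. So we can test whether a word of length $r$ lies in one of them, and rewrite it, by trying all words of length at most $r$ in the generators of that subgroup. Britton reduction in $H_2$ is therefore local and never increases length. In particular, $H_1$ is isometrically embedded in $H_2$. Outside the effective case, this finishes the proof.

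In the effective case, $\Gamma$ is undistorted in $\Pi$. So there is $\mu\geq1$ with $|\pi(q)|_\Gamma\leq\mu|q|_Q$ for $q\in\pi^{-1}(\Gamma)$. A finite search using the word problem of $\Pi$ decides membership in $\pi^{-1}(\Gamma)$ and computes $\psi_3$, without any question about $K$. Apply Lemma \ref{length} again.
\end{proof}

Let $h_1,\dots,h_m$ be the generators of $H_3$, and take new letters $\xi_1,\xi_2,\xi_3$. The elements $q_i=\xi_1^{-i}\xi_2^{5\lambda}\xi_1^i$ freely generate a subgroup of $F(\xi_1,\xi_2)$. Define
$$\Phi(K)=\cR\bigl(H_3,F(\xi_1,\xi_2),\psi_4\bigr),\qquad\psi_4(q_i)=h_i,$$
with stable letter $\xi_3$. Since $h_i=[q_i,\xi_3]$, the letters $\xi_1,\xi_2,\xi_3$ generate $\Phi(K)$. We use them to regard $\Phi(K)$ as a marked group.

\begin{prop}\label{fixed}
There is a left-orderable marked group $K$ with $\Phi(K)=K$ as marked groups. Let $\phi:K\to\Phi(K)=K$ be the inclusion given by the construction, and let $A=K*_\phi$. Then:
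\begin{enumerate}
\item $A$ is left-orderable, $K$ is convex in $A$, and $V$ and $G$ are convex in $K$.
\item The word problem of $K$ is computable, and $|g|_V\leq\frac15|g|_K$ for all $g\in V\leq\Phi(K)=K$.
\item In the effective case, $A$ is finitely presented.
\end{enumerate}
\end{prop}

\begin{proof}
We first examine the presentation of $\Phi(K)$ for an arbitrary marked group $K=\FF/M$. Apart from a finite set independent of $K$, its relations are:
\begin{enumerate}[label=(\alph*)]
\item the relations $M$ in the copy $K\leq V$;
\item the relations $M$ in each $K_\omega$;
\item the relations $[z,x]=1$ for $z\in\cZ$, and the relations of $G$.
\end{enumerate}
The relations (b) follow from (a) by conjugating with $s_\omega$.

In the effective case the relations (c) are redundant too. Indeed, $\pi^{-1}(\Gamma)$ is generated by finitely many generators of $\ker\pi$, together with lifts $\tilde\gamma$ of the generators $\gamma$ of $\Gamma$. Our finite set includes a presentation of $Q$, the relations $\tilde\gamma^{d'}=\tilde\gamma\gamma$, and relations saying that $d'$ centralises $\ker\pi$ and that $Q$ commutes with each $\gamma$. Let $r$ be a relator of $\Gamma$. Then $r(\tilde\gamma)\in\ker\pi$, so these relations give $r(\tilde\gamma)=r(\tilde\gamma)^{d'}=r(\tilde\gamma)r(\gamma)$. Hence they imply $r(\gamma)=1$.

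Now eliminate the generators $h_i$. We obtain an endomorphism $\phi$ of $\FF$ and a set $R\subseteq\FF$, finite in the effective case, such that
$$\Phi(\FF/M)=\FF/\langle\langle R\cup\phi(M)\rangle\rangle$$
for every $M$, with $\phi$ inducing the inclusion of $\FF/M$. Therefore
$$K=\FF/\langle\langle R\cup\phi(R)\cup\phi^2(R)\cup\cdots\rangle\rangle$$
satisfies $\Phi(K)=K$. Moreover $A=\langle X,t\mid R,\ \xi^t=\phi(\xi)\text{ for }\xi\in X\rangle$, which proves (3).

{\bf Part $(1)$}. Apply the construction to any left-orderable marked group. By Lemmas \ref{rope}, \ref{grid} and \ref{V}, $H_1$ is left-orderable, and $V$ and all the associated subgroups of the second step are convex in $H_1$. By Proposition \ref{ADS}, $H_1$ is convex in $H_2$. Using Lemma \ref{rope} for the remaining steps, the output is left-orderable and contains $V$, $G$ and the input as convex subgroups.

Our group $K$ is the limit of the marked groups $\Phi^n(\FF)$, so it is left-orderable. Hence $V$, $G$ and $\phi(K)$ are convex in $K$. Let $\chi:A\to\ZZ$ kill $K$ and send $t$ to $1$. Its kernel is the increasing union
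$$N=\bigcup_{n\geq0}t^nKt^{-n},$$
in which each term is convex in the next. The union of cones for these inclusions is a cone for $K\leq N$. As $A/N\cong\ZZ$, (1) follows.

{\bf Part $(2)$}. A reduced product of $k$ elements $q_i^{\pm1}$ has length at least $5\lambda k$. So Lemma \ref{length} applies to $\psi_4$ with $\mu=1/(5\lambda)$, and a word of length $r$ in $\xi_1,\xi_2,\xi_3$ has weight at most $r/(5\lambda)$. Together with Lemma \ref{local}, this gives the inequality. It also reduces the word problem of $\Phi(K)$ in length $r$ to that of $K$ in length at most $2r/5$. Since $\Phi(K)=K$, this is a terminating recursion.
\end{proof}

We fix these groups, and write $K_\nu,\phi_\nu,A_\nu,\chi_\nu,N_\nu$ when the index matters. From now on $B$ and $V$ are subgroups of $K$, and the copy of $K$ inside $B$ is $\phi(K)$. Accordingly, $w$ in \eqref{form} is read as $\phi(w)$.

\subsection{The edge group and left-orderability.}

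For $e\in\mathbf{N}$, define subgroups of $K$ by
$$J_e=\langle\phi^n(u),\phi^n(f),\phi^n(y_e),\phi^n(x)\mid n\geq0\rangle,\qquad B_e=\phi(J_e)*F(u,f)*\langle y_e\rangle\leq B.$$
Then $J_e=\langle B_e,x\rangle\leq V$. It follows that
\begin{equation}\label{J}
J_e=\langle x_{bZ}\mid b\in B_e\rangle\rtimes B_e,\qquad J_e\cap B=B_e,\qquad J_e\cap\phi(K)=\phi(J_e).
\end{equation}
An element of $B$ lies in $B_e$ exactly when all its syllables do.

\begin{lem}\label{membership}
There is an algorithm that decides, given $e\in\mathbf{N}$ and $g\in K$, whether $g\in J_e$.
\end{lem}

\begin{proof}
We use recursion on $r=|g|_K$, the case $r=0$ being trivial. Search for a word of length at most $r/5$ in the generators of $V$ that represents $g$. If there is none, then $g\notin V$ by Proposition \ref{fixed}(2), so $g\notin J_e$. Otherwise, rewrite this word as
$$g=x_{b_1Z}^{\pm1}\cdots x_{b_lZ}^{\pm1}\,b_{l+1},$$
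where the product of the first $l$ factors is freely reduced and each $b_i\in B$ has length at most $2r/5$. By \eqref{J}, $g\in J_e$ exactly when $b_{l+1}\in B_e$ and $b_1,\dots,b_l\in B_eZ$.

Suppose that a word in the generators of $B$ has fewer than $r$ letters from the generators of $\phi(K)$. Then its normal form in $\phi(K)*F(u,f)*Y$ reduces membership in $B_e$ to membership in $J_e$ for elements of length less than $r$. This deals with $b_{l+1}$.

It remains to test $b\in B_eZ$ when $|b|_B\leq2r/5$. Suppose that $b=b'z$, where $b'\in B_e$ and $z$ is a product of $k$ words of $\cZ^{\pm1}$, with $k$ minimal. If $k>0$, the product is reduced and its first factor is not in $B_e$. The first and third syllables of a core are powers of the same $y_{e'}$. So one of the first two core syllables of this factor lies outside $B_e$, and cancellation with $b'$ stops at that syllable. By Lemma \ref{cores}, $b$ and $z$ have the same last $2k-1$ syllables from $Y$. These include the third core syllable of every factor of $z$.

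Hence $z$ belongs to a finite list that we can compute from $b$. Since $|w|<j$ in \eqref{form}, each word on the list has at most $|b|_B$ letters from the generators of $\phi(K)$. So $bz^{-1}$ has at most $4r/5$ such letters, and we can test whether it lies in $B_e$.
\end{proof}

For an integer $m$, let $\nu(m)\in\{1,2\}$ have the same parity as $m$. The groups $K_1,K_2$ do not depend on $e$. By Lemma \ref{membership}, the right-hand side of the following equation is enumerable, uniformly in $e$. So Kleene's recursion theorem \cite{Rogers}, which holds relative to any oracle, provides an index $e$ with
\begin{equation}\label{kleene}
W_e=\{\text{strings }(w_1,\dots,w_n)\mid\text{for all }m,\text{ the image of }w_m\text{ in }K_{\nu(m)}\text{ lies outside }J_e\}.
\end{equation}
Fix this $e$. For each $\nu$, put $J=J_e$ and $C=\langle t,u,f,y_e,x\rangle\leq A$.

\begin{prop}\label{Cconvex}
The group $C$ is free on $t,u,f,y_e,x$, and $C\cap K=J$. It is a proper convex subgroup of $A$.
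\end{prop}

\begin{proof}
No word of $\cZ$ has its whole core in $B_e$. For a word that comes from an index $e'\neq e$, this is because of its $Y$-syllables. For a word that comes from $e$, the middle syllable lies outside $B_e$ by \eqref{kleene}. Comparing cyclic normal forms using Lemma \ref{cores}, we see that $B_e$ meets every $B$-conjugate of $Z$ trivially. So Lemma \ref{rope}(1), applied to $\beta:V\to B$, shows that
$$J=B_e*\langle x\rangle=\phi(J)*F(u,f,y_e,x),$$
and that $J$ is a free factor of $\beta^{-1}(B_e)$.

Iterating this decomposition, the given generators of $J$ form a free basis. Hence the conjugates of $u,f,y_e,x$ by all powers of $t$ form a free basis of $C\cap N=\bigcup_{n\geq0}t^nJt^{-n}$. So $C$ is free on the five stated elements. By \eqref{J} and induction, $J\cap\phi^n(K)=\phi^n(J)$ for all $n$, and therefore $C\cap K=J$. In particular $v\notin C$.

We turn to convexity. Let $\rho:V\to K$ be the homomorphism that kills $u,f,y,v,x$ and satisfies $\rho(\phi(k))=k$. Then $\rho(J)=J$, and by Proposition \ref{fixed}(2),
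\begin{equation}\label{contract}
|\rho(g)|_K\leq|g|_V\leq\tfrac15|g|_K\qquad(g\in V).
\end{equation}

{\bf Claim}: $J$ is convex in $U=\rho^{-1}(J)$.

The kernel of $\rho$ on $B$ is free on the $\phi(K)$-conjugates of $u,f,y_e,v$, and $\phi(J)$ permutes this basis freely. So $B\cap U$ is the free product of $\phi(J)$ and the free group on a set of orbit representatives, which we may choose to contain $u,f,y_e$. Thus $B_e$ is a free factor of $B\cap U$, and so $\beta^{-1}(B_e)$ is convex in $\beta^{-1}(B\cap U)=U$. Since $J$ is a free factor of $\beta^{-1}(B_e)$, the claim follows.

Choose a cone $P'$ for $V\leq K$ and a cone $P''$ for $J\leq U$. Writing $\rho^{-n}$ for iterated preimages, put $V_n=\rho^{-n}(K)$ and $U_n=\rho^{-n}(J)$. Then
$$J=U_0\leq U_1\leq U_2\leq\cdots\leq V_2\leq V_1\leq V_0=K.$$
The set $\rho^{-n}(P')$ is a cone for $V_{n+1}\leq V_n$, and $\rho^{-n}(P'')$ is a cone for $U_n\leq U_{n+1}$. By \eqref{contract}, each element of $\bigcap_nV_n$ is killed by a power of $\rho$. So $\bigcap_nV_n=\bigcup_nU_n$, and every element of $K\setminus J$ appears at exactly one step of the chain. It follows that
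$$P=\bigcup_{n\geq0}\rho^{-n}(P'\cup P'')$$
is a cone for $J\leq K$. Since $\rho(\phi(k))=k$, we have $t^{-1}Pt=\phi(P)\subseteq P$. The increasing union $\widehat P=\bigcup_{n\geq0}t^nPt^{-n}$ is therefore a cone for $C\cap N\leq N$, and it is normalised by $t$. Hence $\widehat P\langle t\rangle$ is a cone for $C\leq A$.
\end{proof}

\begin{definition}\label{def:S}
Write $f_\nu$ for the element $f$ of $A_\nu$. Let $S=A_1*_CA_2$, where each of $t,u,y_e,x$ in $A_1$ is identified with the element of the same name in $A_2$, and $f_1$ is identified with $f_2t$.
\end{definition}

Propositions \ref{ADS}, \ref{fixed} and \ref{Cconvex} now give:

\begin{cor}\label{LO}
The group $S$ is left-orderable, and $G\leq A_1$ is convex in $S$.
\end{cor}

\subsection{Simplicity.}

The homomorphism $(\chi_1,\chi_2):C\to\ZZ^2$ sends $t$ to $(1,1)$ and $f_1$ to $(0,1)$, so it is onto. This is the purpose of the twist in Definition \ref{def:S}.

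\begin{lem}\label{string}
Every nontrivial normal subgroup $M$ of $S$ contains an element
$$g=\phi_1(w_1)\phi_2(w_2)\cdots\phi_1(w_{n-1})\phi_2(w_n)\qquad\text{with }(w_1,\dots,w_n)\in W_e.$$
\end{lem}

\begin{proof}
Suppose first that $M\leq C$. As $C$ has trivial centre, $1\neq[M,C]\leq M\cap N_1$. Conjugating by a power of $t$, we find $1\neq k\in M\cap\phi_1(K_1)$. Then $k^v$ lies in $M$ and in $B\setminus B_e$. This contradicts $C\cap B=J\cap B=B_e$.

So some element of $M$ acts nontrivially on the Bass--Serre tree of $S$. If it is elliptic, it fixes a vertex and moves an adjacent edge. It then has a conjugate in some $A_\nu\setminus C$, whose commutator with an element of $A_{3-\nu}\setminus C$ is hyperbolic. Thus $M$ contains a hyperbolic element. After conjugation, this element has the form $a_1\cdots a_n$, where $n\geq2$ is even and $a_m\in A_{\nu(m)}\setminus C$.

Moving powers of $t$ to the right, we arrange that $a_m\in N_{\nu(m)}$ for $m\leq n-2$. Choose $h\in C$ with $\chi_1(h)=-\chi_1(a_{n-1})$ and $\chi_2(h)=\chi_2(a_n)$, and replace the last two factors by $a_{n-1}h$ and $h^{-1}a_n$. Now $a_m\in N_{\nu(m)}\setminus C$ for all $m$. After conjugating by a large power of $t$, each $a_m$ equals $\phi_{\nu(m)}(w_m)$ for some word $w_m$. Since $a_m\notin C$, we have $w_m\notin J$ in $K_{\nu(m)}$. By \eqref{kleene}, the string lies in $W_e$.
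\end{proof}

\begin{prop}\label{simple}
The group $S$ is simple.
\end{prop}

\begin{proof}
Let $M$ and $g$ be as in Lemma \ref{string}, and consider the words \eqref{tags} assigned to $e$ and $(w_1,\dots,w_n)$. Each $p_m$ is a word in $u$ and $y_e$, so it represents the same element in both factors of $S$. The element $x\in C$ commutes with $z_m=p_{m-1}\phi_{\nu(m)}(w_m)p_m^{-1}$ in $A_{\nu(m)}$. So it commutes with
$$z_1\cdots z_n=p_0\,g\,p_0^{-1}u^{-1}.$$
Hence $c=[x,u]$ lies in $M$. In each $K_\nu$ we have $d=c^s$, and $\phi_\nu(k)=[\delta_\ell(k),d]$ for all $k$, where $\ell$ is the first row. So $M$ contains $\phi_\nu(K_\nu)$, and therefore $N_\nu$, for $\nu=1,2$. It also contains $t=f_2^{-1}f_1$. Thus $M=S$.
\end{proof}

\subsection{Finiteness properties.}

We use three standard facts from \cite{Bieri}. A finitely presented group of type $\FPinf$ is of type $\Finf$. An amalgam of groups of type $\FPinf$ over a subgroup of type $\FPinf$ is of type $\FPinf$. Finally, by the Bieri--Eckmann criterion, a finitely generated group $A$ is of type $\FPinf$ if $H_n(A;\prod_I\ZZ A)=0$ for all $n\geq1$ and all sets $I$.

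If two endomorphisms $\alpha,\alpha'$ of a group $K$ have commuting images, their pointwise product $\alpha\cdot\alpha'$ is an endomorphism. Call $\phi\in\mathrm{End}(K)$ \emph{negligible} if, in the free abelian group on $\mathrm{End}(K)$, it is an integer combination of elements $\alpha\cdot\alpha'-\alpha-\alpha'$ given by such pairs.

\begin{lem}\label{negligible}
The endomorphism $\phi$ of Proposition \ref{fixed} is negligible.
\end{lem}

\begin{proof}
Since $\cG(K)\leq\Phi(K)=K$, the maps $k\mapsto k_\omega$, the maps $\delta_\ell$, and their conjugates by $d$ are endomorphisms of $K$. Work modulo the elements $\alpha\cdot\alpha'-\alpha-\alpha'$. Summing over the sixteen cells by rows and by columns gives
$$\sum_{\text{rows}}\delta_\ell\equiv\sum_{\text{columns}}\delta_\ell,\qquad\sum_{\text{rows}}\delta_\ell^{\,d}\equiv\sum_{\text{columns}}\delta_\ell^{\,d}.$$
For the first row, $\delta_\ell^{\,d}=\delta_\ell\cdot\phi\equiv\delta_\ell+\phi$. For every other line, $\delta_\ell^{\,d}=\delta_\ell$. Subtracting the two congruences gives $\phi\equiv0$.
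\end{proof}

The following criterion is essentially that of \cite{OAI2,OAI3} and \cite{BM}. It is applied there to other systems of homomorphisms, so we include a proof.

\begin{prop}\label{criterion}
If $\phi$ is a negligible injective endomorphism of a finitely generated group $K$, then $A=K*_\phi$ is of type $\FPinf$.
\end{prop}

\begin{proof}
For $r\geq1$, let $\cE_r$ be the simplicial set whose simplices are the tuples in $K$ of diameter at most $r$, based at $1$. It is connected, and $K$ acts freely on it with finitely many orbits in each dimension. The union of the $\cE_r$ is contractible. Every endomorphism of $K$ maps each $\cE_r$ into some $\cE_{r'}$. Say that it \emph{kills degree $n$} if, for every $r$, we can choose $r'$ so that the induced map $H_n(\cE_r)\to H_n(\cE_{r'})$ is zero.

{\bf Claim}: For each $n\geq1$, some power of $\phi$ kills degree $n$.

By induction, some power $\theta$ of $\phi$ kills degrees $1,\dots,n-1$. (For $n=1$, take the identity.) Given $r$, choose $r_1,r_2$ so that $\theta:\cE_r\to\cE_{r_1}$ and $\theta:\cE_{r_1}\to\cE_{r_2}$ vanish on homology in these degrees. Let $D_r$ be the kernel of the map $H_n(\cE_r\times\cE_r)\to H_n(\cE_r)^2$ given by the projections. The K\"unneth formula gives a natural exact sequence
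$$0\to\bigoplus_{i+j=n}H_i(\cE_r)\otimes H_j(\cE_r)\to D_r\to\bigoplus_{i+j=n-1}\mathrm{Tor}\bigl(H_i(\cE_r),H_j(\cE_r)\bigr)\to0,$$
where $i,j\geq1$. Both applications of $\theta\times\theta$ vanish on the outer terms. So their composite $D_r\to D_{r_2}$ is zero.

Let $\Delta$ be the diagonal map, and $\iota_1,\iota_2$ the inclusions of the factors. For $\zeta\in H_n(\cE_r)$ we have $\Delta_*\zeta-\iota_{1*}\zeta-\iota_{2*}\zeta\in D_r$. Hence $\zeta'=\theta^2_*\zeta\in H_n(\cE_{r_2})$ satisfies $\Delta_*\zeta'=\iota_{1*}\zeta'+\iota_{2*}\zeta'$. If $\alpha,\alpha'$ have commuting images, then the homomorphism $(g,h)\mapsto\alpha(g)\alpha'(h)$ maps $\cE_{r_2}\times\cE_{r_2}$ into some $\cE_{r_3}$. Applying it gives
$$(\alpha\cdot\alpha')_*\zeta'=\alpha_*\zeta'+\alpha'_*\zeta'\quad\text{in }H_n(\cE_{r_3}).$$
One value of $r_3$, independent of $\zeta$, works for the finitely many pairs that show $\phi$ to be negligible. So $\phi_*\zeta'=0$ in $H_n(\cE_{r_3})$. Thus $\phi\theta^2$ kills degree $n$, which proves the claim.

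Now let $M=\prod_I\ZZ A$, as a right module. The HNN extension gives an exact sequence
$$H_n(K;M)\xrightarrow{\,1-T\,}H_n(K;M)\to H_n(A;M)\to H_{n-1}(K;M)\xrightarrow{\,1-T\,}H_{n-1}(K;M),$$
where $T$ is induced by $m\otimes\sigma\mapsto mt\otimes\phi(\sigma)$ on chains. The chain modules of $\cE_r$ are finitely generated and free over $\ZZ K$, and $\ZZ A$ is free over $\ZZ K$. Therefore
$$H_n(K;M)=\varinjlim_r\ \prod_I\bigl(\ZZ A\otimes_{\ZZ K}H_n(\cE_r)\bigr),$$
and $T$ acts in each coordinate by $a\otimes\zeta\mapsto at\otimes\phi_*\zeta$. For $n\geq1$, the claim shows that $T$ is nilpotent, so $1-T$ is bijective. For $n=0$, the group is $\prod_I\ZZ[A/K]$ and $T(aK)=atK$. Here $1-T$ is injective, because $T$ raises the value of $\chi$ by one. So $H_n(A;M)=0$ for all $n\geq1$, and $A$ is of type $\FPinf$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Parts (1) and (2) are Corollary \ref{LO} and Proposition \ref{simple}. By Lemma \ref{negligible} and Proposition \ref{criterion}, $A_1$ and $A_2$ are of type $\FPinf$. Since $C$ is free of finite rank, $S$ is of type $\FPinf$. In the effective case, $A_1$ and $A_2$ are finitely presented by Proposition \ref{fixed}(3). Then $S$ is finitely presented, and hence of type $\Finf$.
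\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:F} and \ref{thm:FP}]
Theorem \ref{main} provides the embeddings. For the converse in Theorem \ref{thm:F}, finitely presented simple groups have solvable word problem by Kuznetsov's theorem (see \cite{LS}). This property and left-orderability both pass to finitely generated subgroups.
\end{proof}

\begin{proof}[Proof of Theorem \ref{universal}]
Here no oracle is used. Let $G$ be finitely generated, recursively presented and left-orderable. Run the construction of the effective case with $\cZ=\emptyset$ and $\lambda=1$, taking $\Pi\geq\Gamma$ from Higman's theorem \cite{Higman}. The construction of the fixed point, parts (1) and (3) of Proposition \ref{fixed}, and Lemma \ref{negligible} use neither algorithms nor length estimates. So $G$ embeds in a left-orderable group $A$ of type $\Finf$.

It therefore suffices to find one such $G$ that contains all finitely presented left-orderable groups. An element $w$ of a finitely presented group $H$ survives in some left-orderable quotient exactly when there is a subsemigroup $P$ with $P\cup P^{-1}=H$ and $w\notin P$. Indeed, for such a $P$ the subgroup $P\cap P^{-1}$ is convex, and $w$ acts nontrivially on its cosets. Conversely, order a quotient so that $w$ is negative, and pull back the nonnegative elements.

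The conditions on $P$ form an enumerable set of propositional clauses. By compactness, their unsatisfiability is enumerable, uniformly in $H$ and $w$. So the largest left-orderable quotients of all finitely presented groups are uniformly recursively presented. Applying Lemma \ref{countable} to their direct sum gives the required $G$. Finally, every finitely generated subgroup of the resulting group $A$ is left-orderable and recursively presented.
\end{proof}

\end{document}
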